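\documentclass[a4paper]{article}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cO}{{\cal O}}
\newcommand{\Spec}{\mathop{\rm Spec}}
\begin{document}
\title{{\bf Minimal models over nonreduced bases and quasi-projectivity of moduli spaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}\noindent
We show that every step of the minimal model program with scaling of a smooth projective variety deforms along with any projective deformation of the variety over an Artin ring. The flips are obtained by taking traces over derived spaces of stable maps. It follows that twisted pluricanonical direct images of smooth projective families commute with arbitrary base change, and that the moduli space of non-uniruled polarized manifolds, with its natural scheme structure, is quasi-projective.
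\end{abstract}
\tableofcontents

\section{Introduction}

Let $f : X \longrightarrow S$ be a smooth projective family. Narasimhan and Simha \cite{ns} introduced their metric on $mK_{X/S}$ in order to construct the moduli space of canonically polarized manifolds. The semipositivity of its curvature is the subject of \cite{ts} and \cite{bp}. Positivity of this kind is the source of ample line bundles on moduli spaces. In this way Viehweg \cite{vi} proved that polarized manifolds with semiample canonical bundle have quasi-projective moduli. Schumacher and Tsuji \cite{st} asserted quasi-projectivity without a condition on the canonical bundle. Koll\'ar \cite{ko1} gave uniruled counterexamples and noted that the non-uniruled case remained open. Recently Jiang \cite{ji} treated the normalized moduli space of klt good minimal models.

To handle a non-nef canonical bundle one wants to replace the fibers by their minimal models. Over a smooth curve one can run the minimal model program (MMP) on the total space (\cite{km1,dfh}), and pluricanonical forms extend by Siu's theorem (\cite{si}; see \cite{lpwz} for K\"ahler families). But moduli spaces have nilpotents, and a nilpotent thickening of a quasi-projective variety need not be quasi-projective. An obstructed infinitesimal deformation lies in no family over a curve, so these methods do not apply to it. The infinitesimal methods of Levine \cite{le} and Cao--P\u{a}un \cite{cp} require a smoothness or integrability condition on the form to be extended.

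Our main result is that the MMP of a smooth variety deforms to all orders. Here $A$ is a local Artin $\mathbb{C}$-algebra with residue field $\mathbb{C}$.

\begin{theorem}\label{main}
Let $X_A$ be smooth and projective over $A$, with connected closed fiber $X$. Let $X=X^0\dashrightarrow X^1\dashrightarrow\cdots$ be a $K_X$-MMP with scaling of an ample divisor, with extremal contractions $c_i:X^i\to\bar X^i$. Let $U^i\subset X^i$ be the open set where $X^i\dashrightarrow X$ is an open immersion.
\begin{enumerate}
\item Each $X^i$ has a unique flat deformation $X^i_A$ which agrees with $X_A$ on $U^i$.
\item Each $c_i$, birational or of fiber type, extends to a morphism $X^i_A\to \bar X^i_A$ of flat deformations. If $c_i$ is birational, then $X^{i+1}\to\bar X^i$ extends to $X^{i+1}_A\to\bar X^i_A$.
\item For every line bundle ${\cal G}$ on $X_A$, the direct image ${\cal G}^i$ of ${\cal G}|_{U^i}$ on $X^i_A$ is flat over $A$, and its restriction to $X^i$ is reflexive. $\square$
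\end{enumerate}
\end{theorem}
There is no condition on the Kodaira dimension, and the scaling divisor need not lift to $X_A$. Note that $X^i$ is in general singular; the proof always returns to the smooth variety $X$.

The first consequence extends the invariance of twisted plurigenera \cite{si}, for ample twists, to nonreduced bases.

\begin{theorem}\label{direct}
Let $f:X\to S$ be a smooth projective morphism to a scheme of finite type over $\mathbb{C}$, and let ${\cal L}$ be an $f$-ample line bundle. Then for every $m\geq 1$ the sheaf $f_*(\omega_{X/S}^m\otimes{\cal L})$ is locally free and commutes with every base change. $\square$
\end{theorem}

The second answers the question left open in \cite{ko1}.

\begin{theorem}\label{moduli}
The coarse moduli space $M_\Phi$ of non-uniruled polarized manifolds with Hilbert polynomial $\Phi$, with its natural, possibly nonreduced, structure, is a quasi-projective scheme. $\square$
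\end{theorem}
The abundance conjecture is not used.

The paper is arranged as follows. Section 2 contains preliminaries. Section 3 is the core: we extend the deformation across the codimension two points of $X^i\setminus U^i$. The obstruction is an infinitesimal form of Rossi's nonfillability phenomenon \cite{ro}. We measure it by residues along moving curves, as in Abel's theorem (cf. \cite{gr}), and prove that these residues have no poles because they are traces of endomorphisms of a perfect complex. Section 4 proves Theorems \ref{main} and \ref{direct}, and Section 5 proves Theorem \ref{moduli}.

We work over $\mathbb{C}$. An open set is called {\bf big} if its complement has codimension at least two.

\section{Preliminaries}

\subsection{The minimal model program with scaling}\label{mmp}

Let $X$ be a smooth projective variety and $L$ an ample $\mathbb{Q}$-divisor.

\begin{definition}
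A {\bf semiample model} of $K_X+L$ is a birational contraction $\phi:X\dashrightarrow Y$ to a normal projective variety such that $N=\phi_*(K_X+L)$ is $\mathbb{Q}$-Cartier and semiample, and $p^*(K_X+L)\geq q^*N$ on a common resolution with projections $p,q$ to $X,Y$. If $N$ is ample, $Y$ is the {\bf ample model}. $\square$
\end{definition}

In an MMP with scaling of $L$, let $\lambda_i$ be the least $t\geq0$ for which $K_{X^i}+tL^i$ is nef, where $L^i$ is the strict transform of $L$. If $\lambda_i>0$, then $c_i$ contracts a $K_{X^i}$-negative extremal ray on which $K_{X^i}+\lambda_iL^i$ vanishes. We use the following facts (\cite{bchm,km2}).
\begin{enumerate}
\item[(a)] $X^i$ is $\mathbb{Q}$-factorial and terminal. We have $R^1c_{i*}\cO=0$, and likewise for the flipped contraction.
\item[(b)] A terminal variety is smooth in codimension two, and the sheaf of any $\mathbb{Q}$-Cartier Weil divisor on it is Cohen--Macaulay (\cite[5.18, 5.25]{km2}).
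\item[(c)] The $\lambda_i$ are rational and nonincreasing, and only finitely many exceed a given positive number. For rational $t>0$ in $[\lambda_i,\lambda_{i-1}]$, where $\lambda_{-1}=\infty$, the variety $X^i$ is a semiample model of $K_X+tL$.
\end{enumerate}

\subsection{Extension across closed subsets}

A flat deformation of a reflexive sheaf on a normal variety is the direct image of its restriction to any big open set. This gives all uniqueness statements below. For existence we use a depth argument which goes back to Schlessinger \cite{sc}.

\begin{lemma}\label{depth}
Let $j:U\to Y$ be a big open set of a normal variety, and ${\cal F}$ a Cohen--Macaulay sheaf with support $Y$. Let ${\cal F}_A$ be a sheaf of flat $A$-modules on $U$ with reduction ${\cal F}|_U$. Suppose that $j_*{\cal F}_A\to{\cal F}$ is surjective outside a closed set of codimension at least three. Then $j_*{\cal F}_A$ is flat over $A$ with reduction ${\cal F}$. $\square$
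\end{lemma}
{\bf Proof of Lemma \ref{depth}}. A composition series of $A$ filters ${\cal F}_A$ with quotients ${\cal F}|_U$. It therefore filters $j_*{\cal F}_A$ with quotients contained in ${\cal F}$. Where $j_*{\cal F}_A\to{\cal F}$ is onto, all these quotients equal ${\cal F}$, and the assertion holds. So we may enlarge $U$ until its complement has codimension at least three. Then $R^1j_*({\cal F}|_U)=0$, and the map is onto everywhere. $\square$

\begin{lemma}\label{root}
Let $Y_A$ be a flat deformation of a terminal variety $Y$, and $j:U\to Y$ a smooth big open set. Let ${\cal G}$ be a line bundle on $U_A$ with reduction $\cO_U(G)$, where $G$ is $\mathbb{Q}$-Cartier on $Y$. If a positive power of ${\cal G}$ extends to a line bundle on the smooth locus of $Y_A/A$, then $j_*{\cal G}$ is flat over $A$ with reduction $\cO_Y(G)$. $\square$
\end{lemma}
{\bf Proof of Lemma \ref{root}}. Let $V\subset Y$ be a small smooth affine open set. Units on $U\cap V$ extend to $V$ and hence lift to $V_A$. So the kernel of ${\rm Pic}(U_A\cap V)\to{\rm Pic}(U\cap V)$ is $H^1(U\cap V,1+\mathfrak{m}_A\cO)$. By the logarithm this is a $\mathbb{Q}$-vector space. The class of ${\cal G}$ is a torsion element of it, hence zero. Now apply Lemma \ref{depth} and (b). $\square$

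\subsection{Quasi-smooth stacks and traces}\label{derived}

A derived Deligne--Mumford stack over a Noetherian $\mathbb{C}$-algebra $\Lambda$ is {\bf quasi-smooth} if its structure sheaf is \'etale locally the Koszul complex of finitely many functions on a smooth $\Lambda$-scheme. Such a structure sheaf has bounded coherent cohomology and finite Tor-dimension over $\Lambda$. So if the stack is proper, $R\Gamma(\cO)$ is a perfect complex over $\Lambda$. Its formation commutes with derived base change.

If $\Omega$ is smooth, separated and of finite type over $\Lambda$, then stable maps of genus $\gamma$ to $\Omega$ form a quasi-smooth derived Deligne--Mumford stack over $\Lambda$, compatibly with base change and of the usual virtual dimension. It is open in the derived stack of maps from the universal prestable curve (\cite{stv}; see \cite{hlp} for mapping stacks over a general base).

\begin{lemma}\label{trace}
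Let $R$ be a ring, $h\in R$ a nonzerodivisor, and ${\cal K}$ a commutative dg $R$-algebra which is perfect as a complex. Suppose that $R[1/h]\to{\cal K}[1/h]$ is a quasi-isomorphism. Then the image of $H^0({\cal K})$ in $R[1/h]$ is $R$. $\square$
\end{lemma}
{\bf Proof of Lemma \ref{trace}}. Multiplication by $b\in H^0({\cal K})$ has a trace in $R$. Traces commute with localization, and over $R[1/h]$ this trace is $b$. $\square$

\section{Extension in codimension two}

Let $X_A$ be smooth and projective over $A$, with connected closed fiber $X$ of dimension $n$. Let $\phi:X\dashrightarrow Y$ be a semiample model of $K_X+L$, with $L$ ample. Let $U\subset Y$ be the big open set where $\phi^{-1}$ is an open immersion. We regard $U$ also as a subset of $X$, and put $Z=Y\setminus U$. This section is devoted to the following theorem.

\begin{theorem}\label{key}
Let $V\subset Y$ be a smooth affine open set such that $Z\cap V$ is smooth and irreducible of codimension two, with ideal $(x_1,x_2)$. Then every regular function on $V$ lifts to $\Gamma(V\setminus Z,\cO_{X_A})$. $\square$
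\end{theorem}

\subsection{Twisted curves}\label{twisted}

Fix $z\in Z\cap V$. Let $g:B\to Y$ be a general complete intersection curve of large degree through $z$ and a very general point of $U$. It is smooth, say of genus $\gamma$, and $g^{-1}(Z)$ is a single point $o$. The function $w=x_1\circ g$ is a local parameter at $o$. Let $g_X:B\to X$ be the strict transform. Since $H_2(U,\mathbb{Z})=H_2(Y_{reg},\mathbb{Z})$, the curve $g$ defines a class $\beta\in H_2(X,\mathbb{Z})$. It satisfies
\begin{equation}\label{class}
K_X\cdot\beta=K_Y\cdot B,\qquad (K_X+L)\cdot\beta=N\cdot B .
\end{equation}
In general $\beta$ is not the class of $g_X$.

Choose a relative very ample divisor $D_A\subset X_A$ whose reduction $D$ does not contain $g_X(B)$, such that $T_X(D)$ is globally generated and $\deg g_X^*D>2\gamma-2$. Put $k=D\cdot\beta$ and $\delta_0=g^*\phi_*D\in S^kB$. Choose a very ample divisor $H$ on $Y$ and a member $N'$ of a multiple of $N$, both missing $z$.

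Take a general point $\infty\in B$ and an affine neighborhood $U'\subset U$ of $g(\infty)$ which is disjoint from $D,H,N'$ and has \'etale coordinates $y:U'_A\to\mathbb{A}^n_A$. Take an affine neighborhood $B'$ of $\infty$ with a function $v$ whose divisor is $\infty$. Fix $e>2k+2\gamma$ so large that $g^*T_Y(e\infty)$ is globally generated and
\begin{equation}\label{vanish}
H^1(B,g^*T_Y(e\infty))=H^0(B,g^*T_Y(-e\infty))=0 .
\end{equation}
We set
\[
d=-K_X\cdot\beta+n(1-\gamma)+ne=h^0(B,g^*T_Y(e\infty)).
\]

The map $g$ may be rigid. To make it move we allow poles at $\infty$. Let $P$ be the space of Laurent polynomials $c(v)=\sum_{-e\leq i<e}c_iv^i$ with $c_i\in\mathbb{C}^n$. Put $\Pi=P\times S^kB$, with base point $(0,\delta_0)$. Let $(\Lambda_0,\mathfrak{n})$ be the complete local ring of $\Pi$ there, and set
\[
\Lambda=A\otimes\Lambda_0,\qquad \Lambda_{(j)}=\Lambda/\mathfrak{n}^j\Lambda\quad(j\geq1).
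\]
Over $\Lambda_{(j)}$ the $c_i$ are nilpotent. Hence $y\mapsto y+c(v)$ defines an automorphism of $U'_A\times(B'\setminus\infty)$. Use it to glue $U'_A\times B'$ to $X_A\times(B\setminus\infty)$. The result $\Omega_j$ is smooth over $B\times\Spec\Lambda_{(j)}$. Its underlying space is open in $X\times B$, and it contains $D_A\times(B\setminus\infty)$ as a Cartier divisor.

Consider stable maps $u:C\to\Omega_j$ of genus $\gamma$ and class $(\beta,1)$. The curve $C$ consists of a copy of $B$ and trees of rational curves $T_i$, the {\bf tails}, attached at points $b_i$. We have $b_i\neq\infty$ because $U'$ is affine. Write $\pi:C\to B$ for the projection and $\alpha$ for the restriction of $u$ to $B$. To $u$ we attach the jet of $\alpha$ modulo $v^e$ at $\infty$, computed in the chart $U'_A\times B'$, and the divisor
\begin{equation}\label{divisor}
\delta(u)=\alpha^*D+\sum_i(D\cdot T_i)\,b_i .
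\end{equation}

The jet is a morphism from the derived stack of stable maps to a smooth scheme. So is $\delta$, on the open set where $H^1(C,u^*\cO(D))=0$ (cf. \cite{gi}). Indeed, consider the stack of curves $C\to B$ as above, with a line bundle of degree $k$ which is nef on the tails and has no $H^1$, and a section which is nonzero on $B$. This problem is unobstructed, so the stack is smooth and equals its derived version. On its product with $B$, the pushforward of the zero divisor is a relative Cartier divisor. This defines a morphism to $S^kB$, with values (\ref{divisor}).

Fix a lift to $A$ of the jet of $g$. Let ${\cal M}_j$ be the derived locus where the jet of $u$ is this lift and $\delta(u)$ is the tautological point of $S^kB(\Lambda_{(j)})$. It is quasi-smooth over $\Lambda_{(j)}$ of relative virtual dimension
\[
-K_X\cdot\beta+n(1-\gamma)-ne-k=d-\dim\Pi ,
\]
and the ${\cal M}_j$ are compatible with base change.

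\begin{lemma}\label{proper}
The closed points of ${\cal M}_j$ are the stable maps to $X\times B$ of class $(\beta,1)$ with $\alpha=g_X$ and with no tails except over $o$. In particular ${\cal M}_j$ is proper. $\square$
\end{lemma}
{\bf Proof of Lemma \ref{proper}}. The maps $\alpha$ and $g_X$ have $D$-degree at most $k$ and agree to order $e>2k$ at $\infty$. So they are equal. Since $\delta_0=g_X^*D$ away from $o$, (\ref{divisor}) forces $b_i=o$. The converse is clear. These maps form a closed subset of the proper stack of stable maps to $X\times B$. $\square$ \vspace{3mm}

We call these stable maps the {\bf central curves}. By Section \ref{derived}, the complexes $R\Gamma({\cal M}_j,\cO)$ form a compatible system of perfect complexes. Hence
\[
{\cal K}=R\varprojlim_j R\Gamma({\cal M}_j,\cO)
\]
is a commutative dg algebra, perfect over $\Lambda$. By the Mittag-Leffler condition, $H^0({\cal K})=\varprojlim H^0({\cal M}_j,\cO)$. The reduction ${\cal K}_0={\cal K}\otimes^L_A\mathbb{C}$ is the same object formed for $A=\mathbb{C}$.

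\subsection{The dimension estimate}\label{estimate}

In this subsection $A=\mathbb{C}$. For small $c\in P$, the gluing by $y\mapsto y+c(v)$ makes sense analytically over a fixed small annulus around $\infty$, on a coordinate ball in $U'$. We get a holomorphic family of complex manifolds $\Omega_c\to B$. Near the central curves, its infinitesimal neighborhoods are the $\Omega_j$.

Let $M$ be the separated analytic Deligne--Mumford stack of pairs $(c,u)$, where $u$ is a stable map to $\Omega_c$ as above with the prescribed jet. Let
\[
\rho:M\longrightarrow\Pi,\qquad\rho(c,u)=(c,\delta(u)).
\]
The central fiber of $\rho$ is compact. We replace $M$ and $\Pi$ by small neighborhoods of this fiber and of the base point, so that $\rho$ is proper. The infinitesimal neighborhoods of the central fiber are the classical truncations of the ${\cal M}_j$.

Outside a disk around $\infty$, a curve in $\Omega_c$ maps to $X$. Capping it off inside the coordinate ball gives its homology class in $X$. If ${\cal T}$ is the relative tangent bundle of $\Omega_c\to B$, then $\deg\alpha^*{\cal T}=-K_X\cdot\alpha$, because the gluing is a translation.

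The same gluing can be done with $Y$ in place of $X$. The sections near $g$ with the prescribed jet, with $c$ varying, have tangent space $H^0(g^*T_Y(e\infty))$ and obstruction space $H^1(g^*T_Y(e\infty))$. By (\ref{vanish}) they form a manifold of dimension $d$ which is embedded in $P$ by $c$. Write them as $g_c$, and let
\[
W=\{(c,g_c^*\phi_*D)\}\subset\Pi .
\]
The evaluation $G(c,w)=g_c(w)$ is a submersion to $Y$ near $(0,o)$. So the set $W_Z$ of those $c$ for which $g_c$ meets $Z$ has dimension less than $d$. For $c\notin W_Z$ we may regard $g_c$ as a curve in $\Omega_c$ of class $\beta$. By Gromov compactness, as $c\to0$ these curves subconverge to central curves. Hence they belong to $M$ once $\Pi$ is small.

\begin{lemma}\label{dimension}
After shrinking $\Pi$, there is a closed analytic set $\Sigma\subset\Pi$ containing $W_Z$, with $\dim\Sigma<d$, such that $\rho$ maps $M\setminus\rho^{-1}(\Sigma)$ isomorphically onto $W\setminus\Sigma$. The inverse is $c\mapsto g_c$. $\square$
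\end{lemma}
{\bf Proof of Lemma \ref{dimension}}. Fix a closed disk $\Delta$ around $o$ such that $g(\Delta)$ misses $H$ and $N'$. By shrinking $\Pi$ we make all curves of $M$ uniformly close to $g$ outside the interior of $\Delta$. For $(c,u)\in M$ put $\alpha_Y=\phi\circ\alpha$. Outside $\Delta$ it meets $H$ and $N'$ as often as $g$ does, and inside $\Delta$ it meets them nonnegatively. Thus
\begin{equation}\label{semicont}
N\cdot\alpha_Y\geq N\cdot B,\qquad H\cdot\alpha_Y\geq H\cdot B,
\end{equation}
and the second is an equality only if $\alpha_Y(\Delta)$ misses $H$. \vspace{2mm}

{\it Curves without tails.} Put $H_X=p_*q^*H$. The negativity lemma gives $p^*H_X\geq q^*H$, so
\[
H\cdot\alpha_Y\leq H_X\cdot\alpha=H_X\cdot\beta=H\cdot B .
\]
Hence $\alpha_Y(\Delta)$ lies in the affine variety $Y\setminus H$. By the maximum principle $\alpha_Y$ is close to $g$ on $\Delta$ as well. Therefore $\alpha_Y=g_c$. If $c\notin W_Z$, the curve lies in $U$, where its deformation problems in $X$ and in $Y$ coincide. So $\rho$ is a local isomorphism onto $W$ there. The remaining curves without tails are determined by points of $W_Z$. \vspace{2mm}

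{\it Curves with tails.} Let $T=\sum T_i$, so that $\beta=\alpha+T$. The divisor $p^*(K_X+L)-q^*N$ is effective and misses $U$. By (\ref{class}) and (\ref{semicont}),
\[
(K_X+L)\cdot\alpha\geq N\cdot\alpha_Y\geq N\cdot B=(K_X+L)\cdot\beta .
\]
In other words
\begin{equation}\label{drop}
-K_X\cdot\alpha\leq -K_X\cdot\beta-L\cdot T .
\end{equation}

Next consider the bundle ${\cal F}=u^*{\cal T}(D)\otimes\pi^*\cO_B(e\infty-\delta(u))$ on $C$. For a central curve it is globally generated on the tails, and $H^1(B,{\cal F}|_B)=0$ because $e-k>2\gamma-2$. So $H^1(C,{\cal F})=0$. By semicontinuity this holds on all of $M$, after shrinking. Then also $H^1(B,{\cal F}|_B)=0$. By (\ref{divisor}), ${\cal F}|_B$ is a subsheaf of full rank of $\alpha^*{\cal T}(e\infty)$. Hence $H^1(B,\alpha^*{\cal T}(e\infty))=0$. The space of pairs $(c,\alpha)$ has tangent space $H^0(B,\alpha^*{\cal T}(e\infty))$. By Riemann--Roch and (\ref{drop}), its dimension is at most $d-L\cdot T$.

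It remains to count the positions $b_i$. The nonfree rational curves of $L$-degree at most $L\cdot\beta$ lie in a proper closed subset $X'\subset X$. Since $B$ contains a very general point, $X'$ does not contain $g_X(\Delta)$. After shrinking, it contains no $\alpha(\Delta)$. So for given $\alpha$, a tail with $\alpha(b_i)\in X'$ has finitely many possible positions. A tail with $\alpha(b_i)\notin X'$ contains a free rational curve $\Gamma$. As $K_X+L$ is $\mathbb{Q}$-linearly equivalent to an effective divisor,
\[
L\cdot T_i\geq L\cdot\Gamma\geq-K_X\cdot\Gamma\geq2 .
\]
Stratify by the degrees of the tails and the number $l$ of tails of the second kind. The image of a stratum under $\rho$ has dimension at most $d-L\cdot T+l$. This is less than $d$, since $L\cdot T>0$ and $L\cdot T\geq2l$. \vspace{2mm}

The curves which have a tail or do not lie in $U$ form a closed analytic subset of $M$. Let $\Sigma$ be the union of $W_Z$ and its image under the proper map $\rho$. $\square$

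\subsection{Application of the trace}

We return to a general $A$. Let $\xi_1,\dots,\xi_d$ be general linear combinations of local coordinates on $\Pi$ centered at the base point. They are coordinates on $W$, and they define a finite map on $W\cup\Sigma$. Since $\dim\Sigma<d$, some nonzero convergent series $h(\xi)$ vanishes on $\Sigma$. Put $R_0=\mathbb{C}[[\xi]]$ and $R=A[[\xi]]\subset\Lambda$.

\begin{lemma}\label{regular}
The map $R[1/h]\to{\cal K}[1/h]$ is a quasi-isomorphism, and the image of $H^0({\cal K})$ in $R[1/h]$ is $R$. $\square$
\end{lemma}
{\bf Proof of Lemma \ref{regular}}. Local Koszul presentations lift along nilpotent thickenings. So $R\varprojlim\cO_{{\cal M}_j}$ is locally the Koszul complex of $r$ functions on a smooth formal $\Lambda$-scheme of dimension $d+r$.

Take $A=\mathbb{C}$ first. The cohomology sheaves of this complex are coherent on the completion $\hat M$ of $M$ along the central fiber. The one in degree zero is $\cO_{\hat M}$. Let $h'$ be any holomorphic germ on $\Pi$ vanishing on $\Sigma$. Where $h'\neq0$, the stack $M$ has dimension $d$, so the $r$ functions form a regular sequence. Checking on complete local rings, we see that a power of $h'$ kills the other cohomology sheaves. By GAGA and Grauert's comparison theorem, applied to the coarse space, $H^i(\hat M,\cO)$ is the completed stalk of $R^i\rho_*\cO_M$. Lemma \ref{dimension} now gives
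\begin{equation}\label{generic}
{\cal K}_0[1/h']\simeq\hat\cO_W[1/h'] .
\end{equation}

Hence, for any $A$, the cohomology of ${\cal K}$ is supported on $W\cup\Sigma$, and so it is finite over $R$. As $\Lambda$ is flat over $R$, the complex ${\cal K}$ has finite Tor-dimension over $R$. Thus it is perfect over $R$. By (\ref{generic}) with $h'=h$, the map $R[1/h]\to{\cal K}[1/h]$ is a quasi-isomorphism after $\otimes_A^L\mathbb{C}$. So it is a quasi-isomorphism, and Lemma \ref{trace} applies. $\square$

\subsection{Proof of Theorem \ref{key}}

Let $0\neq t\in A$ satisfy $t\mathfrak{m}_A=0$, and put $A'=A/(t)$. By induction it is enough to lift to $A$ a given function $f'\in\Gamma(V\setminus Z,\cO_{X_{A'}})$. Choose lifts $f_i$ on the affine sets $V_i=V\cap\{x_i\neq0\}$, $i=1,2$, and write
\[
f_1-f_2=t\zeta,\qquad\zeta\in\cO_Y(V_1\cap V_2).
\]
We must show that the class of $\zeta$ in $H^1(V\setminus Z,\cO_Y)=H^2_Z(V,\cO_Y)$ is zero. This module is an increasing union of extensions of free $\cO_{Z\cap V}$-modules. So it suffices to show that the class vanishes at $z$.

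The submersion $G$ induces a faithfully flat map $\cO_{Y,z}\to R_0[[w]]$. We pull back $x_1,x_2,\zeta$ by it without changing notation. It now suffices to prove
\begin{equation}\label{goal}
\zeta\in R_0[[w]][1/x_1]+R_0[[w]][1/x_2].
\end{equation}
By Weierstrass preparation, $x_1$ is a unit times $w-w_0$, with $w_0\in R_0$. Since $h$ vanishes on $W_Z$, the functions $x_1,x_2$ generate the unit ideal of $R_0[[w]][1/h]$. Hence
\begin{equation}\label{split}
\zeta=\zeta_1-\zeta_2,\qquad \zeta_1=\sum_{i\geq1}\frac{r_i}{(w-w_0)^i},\qquad \zeta_2\in R_0[[w]][1/hx_2],
\end{equation}
with finitely many nonzero $r_i\in R_0[1/h]$. We claim that $r_i\in R_0$.

Let $B_1\subset B\setminus\{o,\infty\}$ be a nonempty affine open set with $g(B_1)\subset V_1$. By Lemma \ref{proper}, the universal curve over ${\cal M}_j$ contains ${\cal M}_j\times B_1$, and $u$ maps this set to $V_1\subset X_A$. So
\[
f_1\circ u\in H^0({\cal M}_j,\cO)\otimes\cO(B_1).
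\]
For $l\geq1$ take the coefficient of $w^{-l}$ in the Laurent expansion at $o$, and pass to the limit in $j$. We obtain $a_l\in H^0({\cal K})$. By Lemma \ref{regular}, its image in $R[1/h]$ lies in $R$.

To compute this image, choose a central curve in the closure of $M\cap\{h\neq0\}$. Let $Q$ be the complete local ring at this point of the classical formal stack defined by the ${\cal M}_j$, and put $Q_0=Q/\mathfrak{m}_AQ$. As in the proof of Lemma \ref{regular}, $Q_0[1/h]$ is defined by a regular sequence. So $Q[1/h]$ is flat over $A$. The $\xi_i$ have independent differentials on a branch of $M$ on which $h\neq0$, so $R_0[1/h]\to Q_0[1/h]$ is injective. By flatness over $A$, so is $R[1/h]\to Q[1/h]$.

By Grothendieck's existence theorem, the completion of the universal map over $o$ comes from a proper scheme $C'\to\Spec Q[[w]]$ and a morphism $u:C'\to X_A$. Put $S'=\Spec Q[[w]][1/h]$. By Lemma \ref{dimension}, $C'$ is isomorphic to $S'$ where $h\neq0$, and $u$ maps $S'$ to $V\setminus Z$ with reduction $G$.

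The scheme $S'$ is affine and flat over $A$. So $f'\circ u$ lifts to a function $F$ on $S'$. Write $f_i\circ u=F+te_i$ where $x_i\neq0$. Then $e_1-e_2=\zeta$. By (\ref{split}), the functions $e_i-\zeta_i$ glue to a function on the reduction of $S'$ modulo $\mathfrak{m}_A$. Absorbing it in $F$, we get
\[
f_1\circ u=F+t\zeta_1,\qquad F\in Q[[w]][1/h].
\]
Expand this in $\bigl(\varprojlim_j(Q/\mathfrak{m}_Q^j)((w))\bigr)[1/h]$ and take the coefficient of $w^{-l}$:
\[
a_l=t\sum_{i\leq l}\binom{l-1}{i-1}\,r_i\,w_0^{\,l-i}.
\]
This holds in $Q[1/h]$, hence in $R[1/h]$. The left side lies in $R$, so the sum lies in $R_0$. Induction on $l$ gives $r_l\in R_0$, as claimed.

Thus $\zeta_1\in R_0[[w]][1/x_1]$. Then $\zeta_2=\zeta_1-\zeta$ lies in both $R_0[[w]][1/x_1x_2]$ and $R_0[[w]][1/hx_2]$. Since $x_1$ and $h$ are coprime, $\zeta_2\in R_0[[w]][1/x_2]$. This proves (\ref{goal}) and Theorem \ref{key}. $\square$

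\begin{remark}
Smoothness of $X$ makes ${\cal K}$ perfect, projectivity makes ${\cal M}_j$ proper, and the scaling gives (\ref{drop}). The argument does not cover singular or nonprojective $X$, nor an MMP without scaling. $\square$
\end{remark}

\section{The minimal model program over Artin rings}

\subsection{Proof of Theorem \ref{main}}

Let $j:U^i\to X^i$ be the inclusion. By Section \ref{mmp}, $X^i$ is a semiample model of $K_X+tL$ for some $t>0$. It is also Cohen--Macaulay and smooth in codimension two. By Theorem \ref{key}, the map $j_*(\cO_{X_A}|_{U^i})\to\cO_{X^i}$ is surjective near the generic point of every codimension two component of $X^i\setminus U^i$. By Lemma \ref{depth}, $j_*(\cO_{X_A}|_{U^i})$ is the structure sheaf of a flat deformation $X^i_A$. This proves (1).

Since $R^1c_{i*}\cO=0$, the sheaf $c_{i*}\cO_{X^i_A}$ defines a flat deformation $\bar X^i_A$, as in \cite{wa}. If $c_i$ is birational, the morphism $X^{i+1}\to\bar X^i$ gives another one in the same way. The two agree on a big open set of $\bar X^i$, so they are equal. This proves (2).

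We prove (3) by induction on $i$, for all ${\cal G}$ at once. Since $c_i$ is extremal and $K_{X^i}$-negative, there are integers $r>0$ and $s$ such that, for ${\cal H}={\cal G}^r\otimes\omega_{X_A/A}^s$, the reduction of ${\cal H}^i$ is the pullback of a line bundle on $\bar X^i$. By induction ${\cal H}^i$ is flat, so it is a line bundle. It descends to $\bar X^i_A$ because $R^1c_{i*}\cO=0$. Pulling back, we see that ${\cal H}^{i+1}$ is a line bundle. The relative canonical sheaf is invertible on the smooth locus of $X^{i+1}_A/A$. Hence ${\cal G}^r$ extends to a line bundle there, and Lemma \ref{root} gives (3) for $X^{i+1}$. $\square$

\subsection{Proof of Theorem \ref{direct}}

Put ${\cal G}=\omega^m\otimes{\cal L}$. By the theorem on formal functions and by cohomology and base change, it suffices to prove that
\[
H^0(X_A,{\cal G})\longrightarrow H^0(X,{\cal G})
\]
is onto when the base is $\Spec A$. Here $X$ now denotes the closed fiber, which we may assume connected. Let $L$ be the $\mathbb{Q}$-divisor $\frac1m{\cal L}|_X$, and $G=m(K_X+L)$. We may assume $H^0(X,G)\neq0$.

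Run an MMP with scaling of $L$ up to the first $i$ with $\lambda_i\leq1$, and put $Y=X^i$. All the steps are $G$-negative and birational, and $K_Y+L_Y$ is nef. Since $L_Y$ is $\mathbb{Q}$-linearly equivalent to a big klt boundary, we can write $L_Y\sim_{\mathbb{Q}}\Theta+H'$ with $(Y,\Theta)$ klt and $H'$ ample. Then $G_Y-(K_Y+\Theta)$ is ample. So $H^1(Y,\cO_Y(G_Y))=0$ by Kawamata--Viehweg vanishing. By Theorem \ref{main} (3), every section of $\cO_Y(G_Y)$ lifts to a section of ${\cal G}^i$.

It remains to show that $H^0(X^l_A,{\cal G}^l)=H^0(X^{l+1}_A,{\cal G}^{l+1})$ for $l<i$. For a flip this is clear, since both are computed on a common big open set. Suppose that $c_l$ contracts a divisor $E$. Let $V$ be the smooth locus of $X^l$. We must show that sections of ${\cal G}^l$ on $V\setminus E$ extend to $V$. By induction on the length of $A$, this follows once $H^1_E(V,\cO(G^l))=0$.

The latter group is filtered by subspaces of $H^0(E\cap V,\cO_E(G^l+aE))$ for $a\geq1$. The singular locus of $X^l$ meets $E$ in codimension at least two. So a general point of $E$ lies on a complete contracted curve contained in $V$. Both $G^l$ and $E$ are negative on this curve. Hence all these spaces vanish. $\square$

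\section{Quasi-projectivity of moduli spaces}

Let ${\cal M}_\Phi$ be the functor which assigns to a scheme $S$ of finite type the set of pairs $(f:X\to S,{\cal L})$, where $f$ is smooth and projective with connected non-uniruled fibers and ${\cal L}$ is $f$-ample with Hilbert polynomial $\Phi$. Pairs are taken up to isomorphism and up to line bundles from $S$. Put $n=\deg\Phi$.

The functor is bounded by Matsusaka's big theorem, and separated by the theorem of Matsusaka and Mumford. It has a coarse moduli space $M_\Phi$, which is a separated algebraic space of finite type (\cite[Chapter 9]{vi}, \cite{kem}).

We shall construct a quasi-finite morphism from $M_\Phi$ to a projective scheme. The device of adding a small multiple of a divisor to get a stable pair is taken from \cite{kx,bi}.

\subsection{Theorems of Koll\'ar and Kov\'acs--Patakfalvi}

Let $Y\to S$ be flat and projective with normal fibers. Let $j:U\to Y$ be an open set which is smooth over $S$ and big in every fiber. We say that a line bundle ${\cal G}$ on $U$ has a {\bf flat hull} if $j_*{\cal G}$ is flat over $S$ with reflexive fibers.

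\begin{theorem}(\cite[Theorem 3.29]{ko2})\label{hull}
There is a locally closed decomposition $S'\to S$ such that the pullback of ${\cal G}$ by $T\to S$ has a flat hull if and only if $T\to S$ factors through $S'$. In particular, the property can be checked on the Artin subschemes of $S$. $\square$
\end{theorem}

\begin{theorem}(\cite[Theorem 8.2]{ko2}, \cite{kp})\label{ksba}
Stable pairs $(Y,\frac1mD)$ of fixed dimension and volume, with $D$ an effective integral divisor, have a projective coarse moduli scheme. In particular, let $Y\to S$ be as above, and let $D$ be the closure of a relative Cartier divisor on $U$. Suppose that the fibers $(Y_s,\frac1mD_s)$ are such pairs, that $D$ is flat over $S$, and that all $\omega_{U/S}^b(cD)$ have flat hulls. Then the family defines a morphism from $S$ to this scheme, compatibly with base change. $\square$
\end{theorem}

\subsection{Families of ample models}

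For a non-uniruled manifold $K_X$ is pseudoeffective (\cite{bdpp}). So $K_X+\lambda L$ is big and has an ample model for every ample $L$ and rational $\lambda>0$.

\begin{lemma}\label{lambda}
There are arbitrarily small rational numbers $\lambda>0$ such that, for every $(X,L)\in{\cal M}_\Phi(\mathbb{C})$, the ample model of $K_X+\lambda L$ is terminal. $\square$
\end{lemma}
{\bf Proof of Lemma \ref{lambda}}. By boundedness and Noetherian induction, it suffices to prove the following for a family over an integral base. Every open interval in $\mathbb{R}_{>0}$ contains a smaller one whose rational points work over a fixed dense open subset of the base.

Run an MMP with scaling on the geometric generic fiber. It yields a terminal model $Y'$ on which $K_{Y'}+tL_{Y'}$ is nef for $t$ in an open subinterval $J$. For rational $t\in J$ these semiample divisors contract the same curves, namely those which are trivial for both $K_{Y'}$ and $L_{Y'}$. So they define the same birational morphism $Y'\to Y$, and $K_{Y'}$ and $L_{Y'}$ descend to $Y$.

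The divisor $L_{Y'}$ is positive on every curve which meets the open set where $Y'$ agrees with $X$. Hence $Y'\to Y$ is small, and $Y$ is terminal.

Choose rational numbers $t_1<t_2$ in $J$. After shrinking the base and passing to a finite cover, $Y$ spreads out to a family of terminal varieties which are the ample models of the fibers for both $t_1$ and $t_2$. By convexity they are the ample models for all rational $t\in[t_1,t_2]$. $\square$ \vspace{3mm}

By boundedness, effective $\mathbb{Q}$-divisors numerically equivalent to $L$ have uniformly bounded multiplicities. Fix $\lambda$ as in Lemma \ref{lambda}, so small that $(X,\Theta)$ is klt for every effective $\Theta\equiv\lambda L$. Write $\lambda=a/m$, where $aL$ is very ample without higher cohomology for all $(X,L)\in{\cal M}_\Phi(\mathbb{C})$.

\begin{lemma}\label{family}
Let $(f:X\to S,{\cal L})\in{\cal M}_\Phi(S)$. The ample models $Y_s$ of $K_{X_s}+\lambda L_s$ form a flat projective family $Y\to S$, compatibly with base change. The schemes $X$ and $Y$ share an open set $U$ which is big in every $Y_s$, and every $\omega_{U/S}^b\otimes{\cal L}^c$ has a flat hull. $\square$
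\end{lemma}
{\bf Proof of Lemma \ref{family}}. By Theorem \ref{direct}, the graded pieces of
\[
{\cal R}=\bigoplus_{l\geq0}f_*(\omega_{X/S}^{lm}\otimes{\cal L}^{la})
\]
are locally free and commute with base change. Stratify $S_{red}$ by finitely many smooth affine varieties. Over each of them ${\cal R}$ is finitely generated by \cite{bchm}. So the fibers of ${\cal R}$ are generated in uniformly bounded degrees, and by Nakayama's lemma so is ${\cal R}$. Thus $Y={\rm Proj}\,{\cal R}$ is flat and projective, with fibers $Y_s$.

Let $U\subset X$ be the open set where the sections in ${\cal R}$ define an \'etale map to $Y$. By flatness this is a fiberwise condition. On each fiber the map is an open immersion with big image. Hence $U\to Y$ is an open immersion.

A power of $\omega_{U/S}^m\otimes{\cal L}^a$ extends to a line bundle on $Y$, and $\omega_{U/S}$ extends to one on the smooth locus of $Y/S$. So a power of $\omega_{U/S}^b\otimes{\cal L}^c$ extends to the smooth locus. Both $K_{Y_s}$ and $L_{Y_s}$ are $\mathbb{Q}$-Cartier. Lemma \ref{root} now gives a flat hull over every Artin subscheme of $S$. Theorem \ref{hull} gives one over $S$. $\square$

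\subsection{Proof of Theorem \ref{moduli}}

Keep the notation of Lemma \ref{family}. Let $\mathbb{P}\to S$ be the bundle of linear systems $|aL_s|$, of relative dimension $r=\Phi(a)-1$. On $Y\times_S\mathbb{P}$ the universal section gives a map
\[
j_*({\cal L}^{-a}|_U)\boxtimes\cO_{\mathbb{P}}(-1)\longrightarrow\cO .
\]
It is a fiberwise injective map of flat sheaves. So it defines a divisor ${\cal D}$ which is flat over $\mathbb{P}$. The fiber of $(Y\times_S\mathbb{P},\frac1m{\cal D})$ over $D\in|aL_s|$ is the log canonical model of the klt pair $(X_s,\frac1mD)$. It is therefore stable. Only finitely many volumes occur, by boundedness. Lemma \ref{family} and Theorem \ref{ksba} give a morphism
\[
\mu:\mathbb{P}\longrightarrow\overline M\subset\mathbb{P}^\nu ,
\]
where the projective moduli scheme $\overline M$ and its embedding are independent of $S$.

The group of automorphisms of $Y_s$ which preserve the linear equivalence class of $mK_{Y_s}+aL_{Y_s}$ is linear algebraic. It is finite, since $Y_s$ is not uniruled. Hence each $\mu_s:|aL_s|\to\mathbb{P}^\nu$ is finite.

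Locally on $S$, the map $\mu$ is given by forms $F_0,\dots,F_\nu$ in $r+1$ variables, of some degree $\varepsilon>0$. Consider the resultant
\[
{\rm Res}\Bigl(\sum_iu_{0i}F_i,\ \dots,\ \sum_iu_{ri}F_i\Bigr).
\]
It is a polynomial in the $u_{li}$ with coefficients in $\cO_S$. Changing the local trivializations multiplies it by a unit. At each $s$ it is a power of the Chow form of $\mu_s(|aL_s|)$, and in particular it is nonzero. So its coefficients define a morphism from $S$ to a projective space, compatibly with base change. By boundedness only finitely many $\varepsilon$ occur. The universal property of $M_\Phi$ gives a morphism
\[
\Psi:M_\Phi\longrightarrow{\bf P}
\]
to a finite disjoint union of projective spaces.

We claim that $\Psi$ has finite fibers. Suppose that $(X,L)$ and $(X',L')$ have the same image. Let $\phi:X\dashrightarrow Y$ and $\phi':X'\dashrightarrow Y'$ be their ample models. The linear systems $|aL|$ and $|aL'|$ have the same image in $\overline M$. So for every $D'\in|aL'|$, some isomorphism $\theta:Y'\to Y$ carries $\phi'_*D'$ to a member of $\phi_*|aL|$.

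Such a $\theta$ carries the class of $mK_{Y'}+aL'_{Y'}$ to that of $mK_Y+aL_Y$. There are only finitely many isomorphisms with this property. As $|aL'|$ is irreducible, a single $\theta$ carries all of $\phi'_*|aL'|$ into $\phi_*|aL|$. It maps onto it, since the dimensions agree. The images of $Y$ and $Y'$ under these linear systems are $X$ and $X'$. Hence $(X,aL)\simeq(X',aL')$. Since ${\rm Pic}(X)$ has finite $a$-torsion, this leaves finitely many possibilities for $(X',L')$.

Thus $\Psi$ is a separated quasi-finite morphism of finite type. By Zariski's main theorem for algebraic spaces (\cite[II.6.15]{kn}) it is quasi-affine. Therefore $M_\Phi$ is a scheme and $\Psi^*\cO(1)$ is ample on it. $\square$

\end{document}
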